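\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CalD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\hB}{\widehat{\mathcal{B}}}
\newcommand{\hD}{\widehat{\mathcal{D}}}
\newcommand{\hF}{\widehat{\mathbb{F}}}
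\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{Algebraicity of the comultiplication for Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the comultiplications of the quantum Toda lattice and of truncated
shifted Yangians to a canonical comultiplication for every reductive group,
representation and cocharacter. We prove that it is given by algebraic
functions, to all orders in $\hbar$. Its classical limit is an \'etale Poisson
correspondence between Coulomb branches. For an arbitrary quiver we determine
exactly when it is regular. We also show that in affine type there may be no
regular comultiplication at all.
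\end{abstract}
\maketitle

\section{Introduction}

\subsection{Coulomb branches}
Let $G\supset T$ be a connected complex reductive group with a maximal torus,
and let $N$ be a finite dimensional representation of $G$. Braverman,
Finkelberg and Nakajima~\cite{bfn1} associate with $(G,N)$ an affine Poisson
variety $\CM(G,N)$, the Coulomb branch, and a quantization $\CA(G,N)$. A
cocharacter $\gamma\ne0$ of $T$ gives a smaller pair $(L,N_0)$, formed by its
centralizer in $G$ and its fixed subspace in $N$.

Finkelberg, Kamnitzer, Pham, Rybnikov and Weekes~\cite{fkprw} found two
families of homomorphisms which point to a comultiplication
$\CA(G,N)\to\CA(L,N_0)$. For $N=0$ the algebras are quantum Toda lattices,
and they defined the map by hamiltonian reduction. For ADE quivers the
algebras are quotients of shifted Yangians, and they constructed a coproduct
$Y_{\mu'+\mu''}\to Y_{\mu'}\otimes Y_{\mu''}$~\cite[Theorem~4.12]{fkprw}.
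The two agree for $G=GL(n)$, $N=0$~\cite[Theorem~6.12]{fkprw}.

\subsection{Earlier work}
Kamnitzer, Pham and Weekes~\cite{kpw} proved that the Yangian coproduct
quantizes the multiplication of slices. Kamnitzer, Labelle, Leroux-Lapierre,
Pinet and Weekes~\cite[Theorem~2]{kllpw} proved that it descends to the ADE
Coulomb branch algebras when the relevant weight spaces are nonzero. Outside
finite type, Yangian coproducts are infinite sums, see~\cite{gnw}; a
construction for quivers with potential is given in~\cite{cozz}.

For general $(G,N,\gamma)$, Hilburn conjectured that $\CM(L,N_0)$ is an open
subset of $\CM(G,N)$. The conjecture is recorded in the introduction
of~\cite{kpw}, along with the difficulty of extending the Toda construction to
$N\ne0$. ADE quivers are treated in~\cite{kp}, central $\gamma$
in~\cite{kwwy}, and the $K$-theoretic case with $N=0$ in~\cite{kato}.

\subsection{Algebraicity}
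We first show that $\CA(G,N)$ has many homomorphisms with the expected leading
terms to a completion of $\CA(L,N_0)$, and that a condition on the quadratic
hamiltonian singles out one of them, $\Delta_\gamma$
(Theorem~\ref{T:formal}). It specializes to the Toda map for every reductive
group (Theorem~\ref{T:toda}) and to the Yangian coproduct for every ADE quiver
and all dimension vectors (Theorem~\ref{T:yangian}).

Our main result is that the formal series defining $\Delta_\gamma$ are
\emph{algebraic functions}, with no hypothesis on $(G,N,\gamma)$. All their
Taylor coefficients in $\hbar$ lie in one finite extension of the function
field (Theorem~\ref{T:alg}). At $\hbar=0$ we obtain \'etale Poisson morphisms
of varieties
$$\CM(L,N_0)\longleftarrow X\longrightarrow\CM(G,N),$$
where $X$ is a punctured \'etale neighbourhood of a divisor at infinity of
$\CM(L,N_0)$ (Theorem~\ref{T:etale}). This is an \'etale local form of
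Hilburn's conjecture.

\subsection{Regularity}
One would like to take $X=\CM(L,N_0)$ and to dispense with the completion. For
a quiver with Tits form $q$ and a splitting $v=v'+v''$ of the dimension
vector, $\Delta_\gamma$ needs no completion if and only if $q(\beta)>0$ for
all $0\ne\beta\le\min(v',v'')$ (Theorem~\ref{T:quiver}). For two vertices
joined by $n$ arrows and $v'=v''=(1,1)$, the image of the quadratic
hamiltonian at $\hbar=0$ is regular for $n=1$, rational with poles for $n=2$,
and irrational for $n\ge3$ (Proposition~\ref{P:kron}). So ``algebraic'' cannot
be improved to ``rational'' in the main result. For $n=2$ no other choice of
coproduct removes the poles (Theorem~\ref{T:nogo}).

We have no numerical criterion of regularity for general $(G,N,\gamma)$, and
we do not know whether some other normalization always gives a rational map.

The element $J$ below, its recursion and its behaviour at infinity are
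modelled on the twist $\CR^-(s)$ of Gautam, Toledano Laredo and
Wendlandt~\cite{gtlw}. Its construction is a Poincar\'e--Birkhoff normal form
argument. Inverting a monopole operator is an idea used in~\cite{kpw,kwwy}.

\section{Coulomb branches and Levi subgroups}

\subsection{Difference operators}
Let $\Lambda$ be the cocharacter lattice of $T$, let $\ft=\operatorname{Lie}T$,
and let $W$ be the Weyl group. The letter $\alpha$ runs over the roots of $G$,
and $\chi$ over the weights of $N$ with multiplicity. Put
$$\CalD=\bigoplus_{\mu\in\Lambda}\BC(\ft,\hbar)\,u^\mu,\qquad
u^\mu f(w)=f(w+\hbar\mu)u^\mu,\qquad u^\mu u^\nu=u^{\mu+\nu}.$$
The \emph{support} of $a=\sum a_\mu u^\mu$ is $\{\mu:a_\mu\ne0\}$. Let
$\CalD^\circ\subset\CalD$ be the subalgebra where the denominators are products
of forms $\ell+k\hbar$, with $\ell$ a root or a nonzero weight and
$k\in\frac12\BZ$. Then $\CalD^\circ/\hbar$ lies in the Poisson algebra
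$D=\BC(\ft)[\Lambda]$, the bracket being induced by $\hbar^{-1}[\ ,\ ]$. For
$k\ge0$ we write
$$(x)_k=\prod_{j=0}^{k-1}(x+j\hbar),\qquad(x)_{-k}=\prod_{j=1}^{k}(x-j\hbar)^{-1}.$$
A \emph{twist} is an automorphism $fu^\mu\mapsto fc_\mu u^\mu$ of $\CalD$. It
amounts to nonzero rational functions with
$c_{\mu+\nu}(w)=c_\mu(w)c_\nu(w+\hbar\mu)$. We denote by $\theta_N$ the twist
with $c_\mu=\prod_\chi(\chi+\hbar/2)_{\chi(\mu)}$.

\subsection{The convolution algebra}
Let $\CO=\BC[[z]]$ and $\CR=\{(gG_\CO,n):n\in gN_\CO\cap N_\CO\}$, a space over
the affine Grassmannian $\Gr_G$. By definition
$\CA=\CA(G,N)=H_\bullet^{G_\CO\rtimes\BC^\times}(\CR)$, where $z^kN_\chi$ has
weight $\chi+(k+\frac12)\hbar$. Push a class forward to the vector bundle with
fibers $gN_\CO$, apply the Thom isomorphism, and expand the result as
$\sum a_\mu[z^\mu]$. This embeds $\CA$ into $\CalD$. The image lies in
$\CalD^\circ$, because the tangent weights of Iwahori orbits have the form
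$\alpha+k\hbar$. Put
$$e_\mu=\prod_{\chi(\mu)<0}(\chi+\hbar/2)_{\chi(\mu)}^{-1}
\prod_{\alpha(\mu)>0}(\alpha)_{\alpha(\mu)}^{-1}.$$
We use the following facts from~\cite[Sections~5 and~6]{bfn1}.
\begin{itemize}
\item[(A1)] $A=\CA/\hbar=\BC[\CM(G,N)]$ is a finitely generated commutative
normal domain.
\item[(A2)] $\BC[\ft,\hbar]^W\subset\CA\subset\CalD^W$ and
$\BC(\ft,\hbar)\otimes_{\BC[\ft,\hbar]^W}\CA=\CalD$. Likewise $A\subset D$ and
$\BC(\ft)\otimes_{\BC[\ft]^W}A=D$.
\item[(A3)] $\CA$ is the sum, over dominant $\lambda$, of the spaces
$\CA^\lambda$ of classes lying over $\overline{\Gr}{}^\lambda_G$. Their
elements are supported on the weights of the irreducible module $V_\lambda$ of
the Langlands dual group. The map $a\mapsto a_\lambda/e_\lambda$ identifies
$\CA^\lambda/\sum_{\nu<\lambda}\CA^\nu$ with $\BC[\ft,\hbar]^{W_\lambda}$.
\end{itemize}
By (A3), any $a\in\CA$ lies in $\sum\CA^\lambda$, where $\lambda$ runs over the
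dominant elements of its support.

\begin{Lem}\label{L:matter}
If $N=N^1\oplus N^2$, then both $\CA(G,N)$ and $\theta_{N^2}(\CA(G,N))$ are
contained in $\CA(G,N^1)$.
\end{Lem}

\begin{proof}
The space $\CR_N$ is closed in two vector bundles over $\CR_{N^1}$, with fibers
$gN^2_\CO$ and $N^2_\CO$. (Over a Schubert variety we divide all lattices by
$z^kN_\CO$, $k\gg0$.) Pushforward and the Thom isomorphism give two maps
$\CA(G,N)\to\CA(G,N^1)$. The first is the identity of $\CalD$. On the class of
the fiber over $z^\mu$, the two maps produce the Euler classes of $z^\mu N^2_\CO$
and of $N^2_\CO$ modulo $z^\mu N^2_\CO\cap N^2_\CO$. The second divided by the
first is the factor defining $\theta_{N^2}$.
\end{proof}

\subsection{Symbols}\label{SS:symbols}
Fix $0\ne\gamma\in\Lambda$, and choose the Borel subgroup so that $\gamma$ is
dominant. Write $N=N_-\oplus N_0\oplus N_+$ according to the sign of
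$\chi(\gamma)$. Put $\CB=\CA(L,N_0)\subset\CalD$ and $B=\CB/\hbar$. Note that
$u^{\pm\gamma}\in\CB$. Choose a positive definite $W$-invariant integral form
on $\Lambda$, and let
$$C=\tfrac12(w,w)\in\CA\cap\CB,\qquad h=(\gamma,w)\in\CB.$$
We give $fu^\mu$ the \emph{degree} $(\gamma,\mu)$. Then $\CB=\bigoplus\CB_n$ is
graded, while $\CA$ is only filtered, by $\CA_{\le n}=\CA\cap\CalD_{\le n}$.
Let $\theta$ be the twist with
\begin{equation}\label{E:theta}
c_\mu=\prod_{\alpha(\gamma)>0}(\alpha)_{\alpha(\mu)}
\prod_{\chi(\gamma)<0}(\chi+\hbar/2)_{\chi(\mu)}.
\end{equation}
The \emph{symbol} $\sigma_n(a)$ of $a\in\CA_{\le n}$ is the degree $n$
component of $\theta(a)$. Since $e_\gamma c_\gamma=1$, there are
$M,M_1\in\CA^\gamma$ with symbols $u^\gamma$ and $hu^\gamma$.

\begin{Prop}\label{P:symbol}
\textup{(a)} $\sigma_n(\CA_{\le n})\subset\CB_n$.

\textup{(b)} Every homogeneous element of $\CB$ has the form
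$\sigma_n(a)u^{-k\gamma}$ with $k\ge0$.
\end{Prop}

\begin{proof}
(a) We may assume that $a\in\CA^\lambda$ and $(\gamma,\lambda)=n$. Put
$Y=\overline{\Gr}{}^\lambda_G$ and $Z=\overline{\Gr}{}^\lambda_L$. The points
$z^\mu\in Y$ with $(\gamma,\mu)=n$ are those lying in $Z$. If such a $\mu$ is
$L$-dominant, then it is dominant, since $\lambda-\mu$ is a sum of simple
coroots of $L$. So $\Ad_\ell\fu_\CO\subset\fu_\CO$ for all $\ell\in Z$, where
$\fu$ is the sum of the root spaces with $\alpha(\gamma)>0$. The codimension is
$\sum_{\alpha(\gamma)>0}\alpha(\lambda)=\dim Y-\dim Z$.

Each point of $Z$ has a neighbourhood $Z_1$ on which the $\Ad_\ell\fu_\CO$ have
a common $\gamma$-stable complement $\mathfrak m\subset\fu_\CO$. The map
$\mathfrak m\times Z_1\to Y$, $(x,\ell)\mapsto\exp(x)\ell$, is injective. As $Y$
is normal of the same dimension, it is an open embedding. Thus $Z\subset Y$ is
a regular embedding with normal bundle $\fu_\CO/\Ad_\ell\fu_\CO$.

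The refined pullback along $Z\subset Y$ takes $a$ to an element of $\CA(L,N)$.
It kills $[z^\mu]$ if $z^\mu\notin Z$, and otherwise multiplies it by the Euler
class $\prod_{\alpha(\gamma)>0}(\alpha)_{\alpha(\mu)}$ of the normal space. Now
remove $N_+$ by the first inclusion of Lemma~\ref{L:matter}, and $N_-$ by the
second. The result is $\sigma_n(a)$.

(b) Since $u^\gamma$ is a symbol, the elements in question of a given degree
form a vector space. Let $b\in\CB^\lambda$, with $\lambda$ dominant for $L$.
For $k\gg0$ the coweight $\nu=\lambda+k\gamma$ is dominant, $W_\nu$ is the
stabilizer of $\lambda$ in $W_L$, and $e_\nu c_\nu$ is the function $e_\lambda$
of $(L,N_0)$. By (A3) and (a), there is $a\in\CA^\nu$ such that
$b-\sigma_{(\gamma,\nu)}(a)u^{-k\gamma}\in\sum_{\lambda'<\lambda}\CB^{\lambda'}$.
We conclude by induction on $\lambda$.
\end{proof}

\section{Coproduct}

A hat denotes the completion in which sums may be infinite in the direction of
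negative degree. Let $\partial$ be the derivation of $\CalD$ differentiating
the coefficients along $\gamma\in\ft$. Thus $\partial C=h$ and
$\partial h=(\gamma,\gamma)$. It kills the denominators occurring in $\CB$, and
$\Ad u^\gamma=e^{\hbar\partial}$ is an automorphism of $\CB$ congruent to $1$
modulo $\hbar$. Taking its logarithm, we see that $\partial$ is a locally
nilpotent derivation of $\CB$.

\begin{Def}
A \emph{coproduct} is a $\BC[\hbar]$-algebra homomorphism
$\Delta\colon\CA\to\hB$ such that $\Delta(a)\in\sigma_n(a)+\hB_{<n}$ for all
$a\in\CA_{\le n}$. It is \emph{normalized} if $\Delta(C)-C$ is killed by
$\partial$, that is, commutes with $u^\gamma$. It is \emph{regular} if
$\Delta(\CA)\subset\CB$.
\end{Def}

\begin{Lem}\label{L:recog}
Let $\phi\colon\CA\to\hD$ be a $\BC[\hbar]$-algebra homomorphism with
$\phi(f)\in f+\hD_{<0}$ for $f\in\BC[\ft]^W$. There is a unique
$J\in1+\hD_{<0}$ with $CJ=J\phi(C)$, and $\phi(a)=J^{-1}\theta'(a)J$ for a
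twist $\theta'$. If $\phi$ is a coproduct, then $\theta'=\theta$.
\end{Lem}

\begin{proof}
The operator $\ad C$ multiplies $fu^\mu$ by $C(w)-C(w+\hbar\mu)$, which is
nonzero for $\mu\ne0$. So $J$ is found uniquely, degree by degree. Put
$\phi'=J\phi J^{-1}$. For $f\in\BC[\ft]^W$ the element $\phi'(f)-f$ has negative
degree and commutes with $C$, so it vanishes. By (A2), $\phi'$ extends to a
left $\BC(\ft,\hbar)$-linear map on $\CalD$, with
$\phi'(u^\mu a)=\phi'(u^\mu)\phi'(a)$ for $a\in\CA$. Taking $a\in\BC[\ft]^W$
gives $\phi'(u^\mu)=c'_\mu u^\mu$. Taking $a$ with $a_\nu\ne0$ gives
$c'_{\mu+\nu}(w)=c'_\mu(w)c'_\nu(w+\hbar\mu)$, and $c'_0=1$. If $\phi$ is a
coproduct, the symbols of $\CA^\lambda$ show that $c'_\lambda=c_\lambda$ for
dominant $\lambda$, and these generate $\Lambda$.
\end{proof}

Since $[\CB,\CB]\subset\hbar\CB$, the set $\CG=\exp(\hbar^{-1}\hB_{<0})$ is a
group normalizing $\hB$. Let $\Lambda_\gamma$ be the monoid generated by the
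coroots $\alpha^\vee$ with $\alpha(\gamma)>0$.

\begin{Thm}\label{T:formal}
There is a unique normalized coproduct $\Delta_\gamma$. It has the form
$$\Delta_\gamma(a)=J^{-1}\theta(a)J,\qquad J=\exp(S/\hbar),$$
where $S\in\hD^\circ$ is supported on $-\Lambda_\gamma\setminus\{0\}$. Every
coproduct is conjugate to $\Delta_\gamma$ by an element of $\CG$.
\end{Thm}

\begin{proof}
\emph{Step 1.} The element $x=\theta(M)$ is invertible in $\hD^\circ$. Let
$\CE$ be the closure of $\bigcup_k\theta(\CA)x^{-k}$. By
Proposition~\ref{P:symbol}, the top components of its elements are exactly the
homogeneous elements of $\CB$. As $u^\gamma$ is a unit of $\CB$, successive
approximation gives $x\CE=\CE$. Hence $\CE$ is an algebra, topologically
generated by $\theta(\CA)$ and $x^{-1}$. By (A1), $[\CE,\CE]\subset\hbar\CE$.

\emph{Step 2.} Take any $\tilde h\in\CE$ with top component $h$. Conjugation by
$\exp(b/\hbar)$, with $b\in\CalD^\circ_{-n}$, changes its component of degree
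$-n$ by $nb$ and leaves the higher ones alone. So $J_0^{-1}\tilde hJ_0=h$ for
some $J_0\in\exp(\hbar^{-1}\hD^\circ_{<0})$. The closed subspace
$J_0^{-1}\CE J_0$ is stable under the degree operator $-\hbar^{-1}\ad h$, so it
contains the homogeneous components of its elements. By Step~1 it equals $\hB$.
Thus $J_0^{-1}\theta J_0$ is a coproduct.

We choose $\tilde h=\theta(M_1)\theta(M)^{-1}$. The weights of $V_\gamma$ lie in
$\gamma-\Lambda_\gamma$, so $\tilde h$ and $J_0$ are supported on
$-\Lambda_\gamma$.

\emph{Step 3.} Let $\mathsf T=\hbar^{-1}\ad C$. On $\CB_{-n}$ we have
$[\partial,\mathsf T]=n$. Let $\omega$ be the component of degree $-n<0$ of the
image of $C$ under a coproduct, and put
$$b=\sum_{k\ge1}\frac{(-1)^k}{k!\,n^k}\,\mathsf T^{k-1}\partial^k\omega\in\CB_{-n}.$$
Then $\partial(\omega+\mathsf Tb)=0$, and conjugation by $\exp(b/\hbar)$ replaces
$\omega$ by $\omega+\mathsf Tb$. Doing this for $n=1,2,\dots$ gives a normalized
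coproduct, with $J=J_0K$ for some $K\in\CG$ supported on $-\Lambda_\gamma$.

\emph{Step 4.} By Lemma~\ref{L:recog}, any other coproduct is given by $JK'$
with $K'\in1+\hD_{<0}$. Conjugation by $JK'$ maps $\CE$ into $\hB$, so
$K'^{-1}\hB K'\subset\hB$. If $b/\hbar$, of degree $-n$, is the top component of
$K'-1$, then $K'^{-1}hK'=h+nb+\cdots$, so $b\in\CB$. Replacing $K'$ by
$\exp(-b/\hbar)K'$ and continuing, we get $K'\in\CG$. If the second coproduct is
normalized and $K'\ne1$, then $\partial\mathsf Tb=0$. This is impossible: for the
largest $k$ with $\partial^kb\ne0$ we have
$\partial^{k+1}\mathsf Tb=(k+1)n\,\partial^kb$.
\end{proof}

\subsection{Expansion at infinity}
From now on $\Delta=\Delta_\gamma$ and $\Omega=\Delta(C)-C$. For $a\in\hD$ put
$a(s)=\sum a_\mu(w+s\gamma)u^\mu$. The \emph{order} $\ord a$ is the supremum of
the degrees in $s$ of these coefficients. If it is finite, we expand $a(s)$ in
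$\hD((s^{-1}))$. This expansion is multiplicative.

\begin{Prop}\label{P:order}
\textup{(a)} The elements $J-1$ and $S$ have negative order. For $a\in\CA$,
the series $\Delta(a)(s)$ is a polynomial in $s$ with the same leading term as
$\theta(a)(s)$.

\textup{(b)} $\Delta$ is regular if and only if $\Omega\in\CB$.

\textup{(c)} If $u^\gamma\in\Delta(\CA)$, then $\Delta$ is regular.
\end{Prop}

\begin{proof}
(a) The equation $CJ=J(C+\Omega)$ reads
$\big(C(w)-C(w+\hbar\mu)\big)J_\mu=(J\Omega)_\mu$. For $(\gamma,\mu)<0$ the first
factor has order $1$, while $\ord\Omega\le0$. Descending induction on the degree
gives $\ord(J-1)<0$. The rest follows, since $b(s)$ is a polynomial for
$b\in\CB$.

(b) If $\Omega$ has no components of degree less than $-d$, the same induction
bounds the order of the degree $-n$ component of $J$ by $-n/d$. So
$J(s)\in\CalD[[s^{-1}]]$, and $\Delta(a)(s)$ has coefficients in $\CalD$.

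(c) We have $[u^\gamma,\Delta(C)]=\hbar\big(h+\frac\hbar2(\gamma,\gamma)\big)u^\gamma$.
So $\Delta(\CA)$ contains $hu^\gamma$, then $h^2u^{2\gamma}$, and then
$\big(C-\frac{h^2}{2(\gamma,\gamma)}+\Omega\big)u^{2\gamma}$. The last element is
killed by $\partial$. By (a) it is the leading coefficient of some
$\theta(a)(s)$, so it is a finite sum. Now apply (b).
\end{proof}

\begin{Rem}\label{R:formal}
Conversely, $\ord(J-1)<0$ implies $\ord(J^{-1}[C,J])\le0$, which is the
normalization. So $J$ does not depend on the invariant form. By uniqueness,
$\Omega$ is additive for products of triples $(G,N,\gamma)$, and it vanishes if
$\gamma$ is central. Finally, $\Delta$ preserves the $\pi_1(G)$-grading. To
include mass parameters one therefore adjoins the flavor torus to $G$ and takes
the part of flavor degree zero.
\end{Rem}

The first two cases of the next lemma play the role of the shift homomorphisms
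of~\cite{fkprw}.

\begin{Lem}\label{L:change}
In each of the following cases, the element $\Omega$ of the triple
$(G^1,N^1,\gamma)$ is $\rho(\Omega)$.
\begin{itemize}
\item[(a)] $G^1=G$, $N=N^1\oplus N^2$, $N^2_-=0$, and $\rho$ is the identity.
\item[(b)] $G^1=G$, $N=N^1\oplus N^2$, $N^2_+=0$, and $\rho=\theta_{N^2_0}$.
\item[(c)] $G^1$ and $N^1$ are the centralizer and the fixed subspace of
$\eta\in\Lambda$, where $\ell(\gamma)\ell(\eta)\ge0$ for all roots and weights
$\ell$. The map $\rho$ discards the terms with $(\eta,\mu)\ne0$ and applies the
twist~\eqref{E:theta} of $(L,N_0,\eta)$.
\end{itemize}
\end{Lem}

\begin{proof}
On series supported on $-\Lambda_\gamma$, the map $\rho$ is a homomorphism which
fixes $C$ and $h$ and commutes with $\partial$. In case (c) this holds because
$(\eta,\Lambda_\gamma)\ge0$. For $a\in\CA^\gamma$, formula~\eqref{E:theta} gives
$\rho(\theta(a)u^{-\gamma})=\theta^1(a^1)u^{-\gamma}$. Here $\theta^1$ is the
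twist of the new triple, and $a^1$ is respectively $a$, $\theta_{N^2}(a)$, or
the symbol of $a$ of degree $(\eta,\gamma)$ with respect to $\eta$. By
Lemma~\ref{L:matter} and Proposition~\ref{P:symbol}(a), $a^1\in\CA(G^1,N^1)$.
So Step~2 for the new triple applies to $\rho(\tilde h)$, and $\rho(J_0)$ defines
a coproduct. The same two results, applied to $(L,N_0)$, show that $\rho(K)$
lies in the new group $\CG$. Hence $\rho(J)$ defines a coproduct. It sends $C$
to $C+\rho(\Omega)$, so it is normalized.
\end{proof}

\section{Classical limit and algebraicity}

\subsection{Rational curves}\label{SS:curves}
Let $\BF=\operatorname{Frac}D=\BC(\ft\times T^\vee)$. Let $D'$ be the graded ring
obtained from $D$ by inverting all nonzero homogeneous elements. Its completion
is a field $\hF$ containing $\BF$ and $\widehat D$. Expanding the coefficients at
$\hbar=0$, we write
$$\Delta(a)=\sum_{j\ge0}\hbar^j\Delta_j(a),\qquad\Delta_j(a)\in\hF.$$
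The map $\Delta_0\colon A\to\widehat B$ is the injective Poisson homomorphism
$e^{\{\cdot,S\}}\circ\theta$, where $S$ and $\theta$ are reduced modulo $\hbar$.
Reduction does not raise the order of an element of $\hD^\circ$, so still
$\ord S<0$.

Let $\BL$ be the ring of sums $\sum g_{n,k}s^k$, $g_{n,k}\in D'_n$, in which the
degree $n$ and the order $k$ are both bounded above. Then
$\hF[s]\subset\BL\subset\hF((s^{-1}))$. We regard $\BL$ as a $D$-module through
the homomorphism
$$\Psi\colon D\to\BL,\qquad\Psi(g)=\big(e^{\{\cdot,S\}}g\big)(s).$$
The difference $\Psi(g)-g(s)$ has smaller degree and smaller order than $g$. For
$a\in A$ it follows that $\Psi\theta(a)=\Delta_0(a)(s)$ is a polynomial in $s$
whose leading coefficient lies in $\BF$.

Thus $\Psi\theta$ is a map from the affine line over $\hF$ to $\CM(G,N)$, and
its point at infinity is defined over $\BF$. The next lemma says that this
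curve has no deformations fixing that point. It is an analogue of the familiar
rigidity of a pointed rational curve with trivial normal bundle.

\begin{Lem}\label{L:rigid}
Let $\xi\colon\theta(A)\to\hF[s]$ be a $\BC$-linear derivation along $\Psi$.
Suppose that $\ord\xi(g)<\ord g$ for all $g\ne0$, and that $\ord\xi(C)\le0$.
Then $\xi=0$.
\end{Lem}

\begin{proof}
By (A2), $D$ is formally \'etale over $\theta(A)$, so $\xi$ extends uniquely to
a derivation $D\to\BL$. Let $\partial_1,\partial_2,\dots$ be a basis of invariant
vector fields on the group $\ft\times T^\vee$. Then
\begin{equation}\label{E:xi}
\xi(g)=\sum_i\Psi(\partial_ig)\,\xi_i\qquad\text{for some }\xi_i\in\BL.
\end{equation}
The $\partial_i$ preserve the grading and do not raise the order. Suppose that
$\xi\ne0$.

We claim that $\ord\xi(g)<\ord g$ for all nonzero $g\in D$. By~\eqref{E:xi},
the difference $\ord\xi(g)-\ord g$ has a maximum $k$. The part of $\xi$ raising
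the order by $k$ is a nonzero derivation from the ring spanned by the leading
terms of the $g(s)$ to the domain $\hF[s^{\pm1}]$. If $k\ge0$, it kills the
leading terms coming from $\theta(A)$. But every $g$ is algebraic over
$\theta(A)$, so its leading term is algebraic over those. In characteristic zero
this is a contradiction, and the claim follows.

In particular $\ord\xi(g)<0$ whenever $\partial g=0$. Taking
$g=C-h^2/2(\gamma,\gamma)$, we find that $\xi(h^2)=2\Psi(h)\xi(h)$ has order at
most $0$. Hence also $\ord\xi(h)<0$.

Now let $d$ be the largest degree occurring in the $\xi_i$, and let $\bar\xi_i$
be their components of degree $d$. Then
$\bar\xi(g)=\sum(\partial_ig)(s)\,\bar\xi_i$ is a nonzero derivation of $D$ along
$g\mapsto g(s)$. If $g$ has top component $g_n$, then $\bar\xi(g_n)$ is the
component of $\xi(g)$ of degree $n+d$. So $\bar\xi$ takes all symbols to
polynomials in $s$. By Proposition~\ref{P:symbol}(b), it takes all of $B$ to
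polynomials in $s$.

On the other hand, $\bar\xi$ takes $h$ and the homogeneous elements of
$B^\partial=\ker\partial|_B$ to series of negative order. So it kills them. As
$\partial$ is locally nilpotent on $B$ and $\partial h\in\BC^\times$, we have
$B=B^\partial[h]$, and so $\bar\xi(B)=0$. Since $D$ is algebraic over $B$, we get
$\bar\xi=0$, a contradiction.
\end{proof}

\begin{Thm}\label{T:alg}
For any $G$, $N$ and $\gamma$, there is a finite extension $\BK\subset\hF$ of
$\BC(\ft\times T^\vee)$ which contains $\Delta_j(a)$ for all $a\in\CA$ and all
$j\ge0$.
\end{Thm}

\begin{proof}
Let $\BK$ be generated over $\BF$ by the coefficients of the polynomials
$\Delta_0(a)(s)$, $a\in A$. By (A1) this extension is finitely generated. Let
$\delta$ be a derivation of $\BK$ over $\BF$. Apply it to each coefficient, and
put $\xi(\theta(a))=\delta(\Delta_0(a)(s))$. The leading coefficients lie in
$\BF$, and $\Delta_0(C)(s)-C(s)$ does not depend on $s$. So
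Lemma~\ref{L:rigid} gives $\xi=0$, that is, $\delta=0$. Hence $\BK/\BF$ is
finite. In particular $\BK$ is stable under the $\partial_i$.

Let $j\ge1$, and suppose that $\Delta_0,\dots,\Delta_{j-1}$ take values in $\BK$.
The product of $\hD^\circ$ expands in bidifferential operators in the
$\partial_i$, so
$$\Delta_j(ab)(s)\equiv\Delta_0(a)(s)\,\Delta_j(b)(s)+\Delta_j(a)(s)\,\Delta_0(b)(s)
\pmod{\BK[s]}.$$
Let $\pi\colon\hF\to\hF$ be a $\BK$-linear map with kernel $\BK$. Then
$a\mapsto\pi(\Delta_j(a)(s))$ kills $\hbar\CA$ and defines a derivation
$\xi\colon\theta(A)\to\hF[s]$. We have $\ord\xi(C)\le0$. By
Proposition~\ref{P:order}(a), $\ord\xi(\theta(\bar a))<\ord\theta(a)$ whenever
$a\in\CA$ lifts $\bar a\ne0$.

A lift may have larger order than its reduction, so one more step is needed.
Given $\bar a$, let $a^\sharp\in(\CalD^\circ)^W$ have the same coefficients as
$\bar a$, independent of $\hbar$. By (A3) and induction on the support, there is
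a $W$-invariant product $f$ of forms $\ell+k\hbar$, $\ell\ne0$, with
$fa^\sharp\in\CA$. The orders of $f$ and $\theta(fa^\sharp)$ do not change at
$\hbar=0$. So $\xi$ lowers the order of both $\bar f$ and $\bar f\theta(\bar a)$.
By the Leibniz rule it lowers the order of $\theta(\bar a)$. Now
Lemma~\ref{L:rigid} gives $\xi=0$, so $\Delta_j(a)\in\BK$.
\end{proof}

\subsection{The multiplication correspondence}
The normal affine variety $\Spec B_{\le0}$ contains $\CM(L,N_0)$ as the
complement of the divisor $\{u^{-\gamma}=0\}$, which we call the
\emph{boundary}. The completion of $B_{\le0}$ along the boundary is
$\widehat B_{\le0}$.

\begin{Thm}\label{T:etale}
There is an irreducible affine variety $\overline X$ with an \'etale map to
$\Spec B_{\le0}$ which is an isomorphism over the boundary, and which has the
following property. If $X\subset\overline X$ is the complement of the boundary,
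then $\Delta_0(A)\subset\BC[X]\subset\widehat B$, and the resulting morphism
$X\to\CM(G,N)$ is \'etale and Poisson.
\end{Thm}

\begin{proof}
Let $R^h\subset\widehat B_{\le0}$ be the henselization of $B_{\le0}$ along the
boundary. It is the union of the rings $\BC[\overline X]$, for $\overline X$ as
in the first sentence of the theorem. By Artin--Popescu
approximation~\cite[Tag~0AH5]{stacks}, a root in $\widehat B_{\le0}$ of a
polynomial over $R^h$ is a limit of roots in $R^h$. A nonzero polynomial has
finitely many roots in a domain. So $R^h$ contains every element of
$\widehat B_{\le0}$ algebraic over $B$.

Put $x=\Delta_0(M)$. By (A1) and Proposition~\ref{P:symbol}(b), there is a
finitely generated subalgebra $A'\subset\Delta_0(A)[x^{-1}]\cap\widehat B_{\le0}$
containing $x^{-1}$, such that $A'[x]=\Delta_0(A)[x^{-1}]$ and the top components
of $A'$ span $B_{\le0}$. By Theorem~\ref{T:alg} we can choose $\overline X$ so
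that $\BC[\overline X]$ contains $A'$ and $(xu^{-\gamma})^{\pm1}$.

The map $A'\to\BC[\overline X]/(x^{-1})=B_{\le0}/(u^{-\gamma})$ is surjective.
So $\overline X\to\Spec A'$ is unramified along the boundary, and everywhere
after shrinking $\overline X$. Thus $X\to\CM(G,N)$ is unramified and dominant.
Its target is normal, so it is \'etale~\cite[I.9.5]{sga}. It is Poisson because
$\Delta_0$ is.
\end{proof}

In particular, the series $\Delta_0(a)$ converge in a punctured analytic
neighbourhood of the boundary.

\section{Quivers}

\subsection{Notation}\label{SS:quiver}
Consider a finite quiver, with loops and multiple arrows allowed, and with Tits
form $q(\beta)=\sum_i\beta_i^2-\sum_{i\to j}\beta_i\beta_j$. Take graded spaces
$V=V'\oplus V''$ and $\mathsf W=\mathsf W'\oplus\mathsf W''$, and put $v'=\dim V'$,
$v''=\dim V''$. Let
$$G=\prod_iGL(V_i)\times T_{\mathsf W},\qquad
N=\bigoplus_{i\to j}\operatorname{Hom}(V_i,V_j)\oplus
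\bigoplus_i\operatorname{Hom}(\mathsf W_i,V_i),$$
where $T_{\mathsf W}$ is the diagonal torus of $\mathsf W$. Let $\gamma$ have
weight $0$ on the primed and weight $1$ on the double primed summands. Then
$\CB=\CA'\otimes_{\BC[\hbar]}\CA''$ is the product of the algebras of the two
summands. We write $w_{i,r}$ and $m_{i,k}$ for the coordinates on $\ft$, and use
the form making them orthonormal.

If there are no loops, put $Q_i(z)=\prod_r(z-w_{i,r})$,
$Z_i(z)=\prod_k(z-m_{i,k}-\hbar/2)$, and
\begin{gather*}
E_{i,r}=-\frac{Z_i(w_{i,r})\prod_{j\to i}Q_j(w_{i,r}-\frac\hbar2)}
{\prod_{l\ne r}(w_{i,r}-w_{i,l})}u_{i,r}^{-1},\qquad
F_{i,r}=\frac{\prod_{i\to j}Q_j(w_{i,r}+\frac\hbar2)}
{\prod_{l\ne r}(w_{i,r}-w_{i,l})}u_{i,r},\\
E_i(z)=\sum_r\frac1{z-w_{i,r}}E_{i,r},\qquad
F_i(z)=\sum_r\frac1{z-w_{i,r}-\hbar}F_{i,r},\\
H_i(z)=\frac{Z_i(z)\prod_{j\to i}Q_j(z-\frac\hbar2)\prod_{i\to j}Q_j(z-\frac\hbar2)}
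{Q_i(z)Q_i(z-\hbar)}.
\end{gather*}
By (A3) the coefficients of these series lie in $\CA$. Let $\epsilon$ be the
automorphism of $\CalD$ multiplying $u'_{i,r}$ by $(-1)^{v''_i}$ and $u''_{i,r}$
by $\prod_{i\to j}(-1)^{v'_j}$. It preserves $\CB$. From~\eqref{E:theta} we get
\begin{equation}\label{E:drinfeld}
\begin{aligned}
\epsilon\theta(E_{i,r})&=E'_{i,r},&\quad
\epsilon\theta(F_{i,r})&=H''_i(w'_{i,r}+\hbar)F'_{i,r}&\quad&(r\text{ primed}),\\
\epsilon\theta(E_{i,r})&=H'_i(w''_{i,r})E''_{i,r},&
\epsilon\theta(F_{i,r})&=F''_{i,r}&&(r\text{ double primed}).
\end{aligned}
\end{equation}

\begin{Prop}\label{P:kron}
Consider two vertices $0,1$ joined by $n\ge1$ arrows, with $\mathsf W=0$ and
$v'=v''=(1,1)$. At $\hbar=0$ put $Y=(w'_0-w'_1)(w''_0-w''_1)$ and
$t_i=-F'_iE''_i/Y$. Then
$$\epsilon(\Omega)|_{\hbar=0}=Y(a_0+a_1-2a_0a_1),\qquad
a_0=t_0(1-a_1)^{n-1},\quad a_1=t_1(1-a_0)^{n-1},$$
where $a_0,a_1\in\BC[[t_0,t_1]]$. This function is rational but does not lie in
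$B$ for $n=2$, and it is irrational for $n\ge3$.
\end{Prop}

\begin{proof}
We work at $\hbar=0$, absorb $\epsilon$ into $\theta$, $S$ and $\Delta$, and put
$j=1-i$. Since $S$ commutes with $w'_i+w''_i$ and has negative order,
$\Delta_0(Q_i(z))=Q_i(z)-\Omega_i$, where $\Omega_i$ has negative degree and
$\partial\Omega_i=0$. We have $\Omega=\Omega_0+\Omega_1$.

If $\Omega_i$ were zero, $S$ would commute with $w'_i$ and $w''_i$. The part of
$\Delta_0(\sum_rE_{i,r})$ involving $(u''_i)^{-1}$ would then have top component
$H'_i(w''_i)E''_i\notin B$. So $\Omega_i\ne0$. Therefore the conic
$(z-w'_i)(z-w''_i-s)=\Omega_i$ over $\hF$ is a punctured line, with coordinate
$\zeta=z-w'_i$.

Define $a_0,a_1$ of negative degree by $\Omega_i=Ya_i(1-a_j)$, and put
$y'=w'_i-w'_j$, $y''=w''_i-w''_j$. On the conic,
$$\Delta_0(Q_j(z))(s)=(\zeta+y')(y''+\Omega_i/\zeta)-\Omega_j
=y''\zeta^{-1}\big(\zeta+y'(1-a_j)\big)(\zeta+y'a_i).$$
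In $A[z]$, the product of the polynomials $Q_i(z)E_i(z)$ and $Q_i(z)F_i(z)$ is
congruent to $-Q_j(z)^n$ modulo $Q_i(z)$. So $P=\Delta_0(Q_i(z)E_i(z))(s)$
restricts to a Laurent polynomial in $\zeta$ dividing the $n$-th power of the
displayed one.

The two ends of the conic are $z=\Psi(w'_i)$, where $s\sim-\Omega_i/\zeta$, and
$z=\Psi(w''_i)$, where $s\sim\zeta$. By~\eqref{E:drinfeld}, the leading terms of
$P$ there are $-sE'_i$ and $s^{n-1}E''_i$. Hence $\zeta P$ is a polynomial of
degree $n$ with constant term $E'_i\Omega_i$ and leading coefficient $E''_i$. It
follows that
$$E'_i\Omega_i=E''_i\,y'^{\,n}(1-a_j)^{n-k}a_i^k\qquad\text{for some }0\le k\le n.$$
Comparing degrees gives $(1-k)\deg\Omega_i=-1$, so $k=0$. Since
$E'_iF'_i=-y'^{\,n}$, we obtain $a_i=t_i(1-a_j)^{n-1}$.

For $n=2$ these equations are linear, so $\Omega$ is rational. On the diagonal
$t_0=t_1=t$ we have $\Omega/Y=2a(1-a)$, with $t=a(1-a)^{1-n}$. For $n=2$ this is
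$2t/(1+t)^2$, which has a pole. For $n\ge3$ it is not a rational function of
$t$: it takes different values at $a=0$ and $a=\infty$, where $t$ vanishes.
\end{proof}

\begin{Thm}\label{T:quiver}
For an arbitrary quiver and framing, $\Delta_\gamma$ is regular if and only if
$q(\beta)>0$ for every dimension vector $\beta\ne0$ with $\beta\le v'$ and
$\beta\le v''$.
\end{Thm}

\begin{proof}
By Proposition~\ref{P:order}(b) the question is whether $\Omega$ is a finite
sum. By Lemma~\ref{L:change}(a,b) we may assume $\mathsf W=0$. As $\gamma$ is
minuscule, $M=\sum_{\mu\in W\gamma}e_\mu u^\mu$. Suppose that $\mu$ is obtained
from $\gamma$ by moving $\beta_i$ ones to primed positions at each vertex $i$.
Then
\begin{equation}\label{E:tits}
\ord(e_\mu c_\mu)=\sum_{\chi(\gamma)\chi(\mu)<0}|\chi(\mu)|
-\sum_{\alpha(\gamma)\alpha(\mu)<0}|\alpha(\mu)|=-2q(\beta).
\end{equation}
If all the $q(\beta)$ are positive, then $\Delta(M)=u^\gamma$ and $\Delta$ is
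regular, by Proposition~\ref{P:order}(a,c).

Otherwise choose a minimal $\beta\ne0$ with $q(\beta)\le0$. Apply
Lemma~\ref{L:change}(c), with $\eta$ equal to $-1$ on $v'-\beta$ primed basis
vectors, to $1$ on $v''-\beta$ double primed ones, and to $0$ on the rest. By
Remark~\ref{R:formal}, it is enough to show that $\Omega$ is infinite when
$v'=v''=\beta$. Put $x'=\prod u'_{i,r}$ and $x''=\prod u''_{i,r}=u^\gamma$. The
element $x'x''\in\CA$ is fixed by $\theta$, and by $\Delta$ in view of
Proposition~\ref{P:order}(a). So it commutes with $S$. Suppose that $\Omega$ is
finite, and let $|\beta|=\sum\beta_i$.

\emph{Case $|\beta|=2$.} This contradicts Proposition~\ref{P:kron}, with $n\ge2$.

\emph{Case $|\beta|\ge3$.} Let $\langle\ ,\ \rangle$ be the symmetric form with
$\langle\beta,\beta\rangle=2q(\beta)$, and let $\mathbf e_i$ be the coordinate
vectors. For $\beta_i>0$, minimality gives $q(\mathbf e_i)=1$ and
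$q(\beta-\mathbf e_i)\ge1$, so $\langle\beta,\mathbf e_i\rangle\le q(\beta)$.
Summing, $2q(\beta)\le|\beta|q(\beta)$, whence $q(\beta)=0$. By~\eqref{E:tits},
$\Delta(M)=x''\pm x'$.

Set $\hbar=0$ and write $S(s)=S_1s^{-1}+\cdots$. Then $\Omega=\{h,S_1\}$, so
$S_1$ is a finite sum. Since $\{x'',S\}=x''\partial S$ and
$\{x',S\}=-x'\partial S$, we get
$$\theta(M)(s)=x''\pm x'+(x''\mp x')S_1s^{-2}+O(s^{-3}).$$
Write $x''/x'=u^\nu$. By~\eqref{E:tits}, the support of $(x''\mp x')S_1$ lies in
$W\gamma$ and contains some $\mu$ obtained by moving a single one. No other point
of $\mu+\BZ\nu$ lies in $W\gamma$. But the support of a finite multiple of
$x''\mp x'$ cannot meet a coset of $\BZ\nu$ in exactly one point.

\emph{Case $|\beta|=1$.} There is one vertex, with $g\ge1$ loops. Put $y=w''-w'$
and $t=u'/u''$. Then
$$\theta(M)=u''\pm\frac{(y-\hbar/2)^{2g}}{y(y-\hbar)}\,u'\notin\CB,$$
so $\Omega\ne0$. As $\Omega$ commutes with $u'$ and $u''$, it is a polynomial in
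$t$ over $\BC[\hbar]$, of some degree $d\ge1$. Put
$\mathsf H=\Delta(y^2/2)=y^2/2+2\Omega$ and
$\mathsf M=\Delta(M)=\sum_{k\ge0}f_k(y)t^ku''$. Here $f_0=1$, and
$\mathsf M\ne u''$ by Proposition~\ref{P:order}(a). Since $u'$ and $u''$ shift $y$
by $\mp\hbar$, a direct computation in $\CA$ gives
$$[\mathsf H,[\mathsf H,\mathsf M]]=\hbar^2(\mathsf H\mathsf M+\mathsf M\mathsf H)
-\tfrac14\hbar^4\mathsf M.$$
Give $y,t,u'',\hbar$ the weights $d,2,0,0$. Commutators lower the weight by $d$,
so the parts of top weight satisfy $\{\bar H,\{\bar H,\bar M\}\}=2\bar H\bar M$.
Hence $\{\bar H,\bar M\}^2-2\bar H\bar M^2$ Poisson commutes with $\bar H$. As $t$
divides $\bar M$, this element has the form $\sum_{k\ge2}g_k(y)t^ku''^{\,2}$. Its
first nonzero term would commute with $y^2$, which is impossible for $k\ge2$. So
it vanishes, and $2\bar H=y^2+ct^d$, with $c\ne0$, is a square. This is absurd.
\end{proof}

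The failure of regularity is not caused by our normalization.

\begin{Thm}\label{T:nogo}
For the cyclic quiver with two vertices, $\mathsf W=0$ and $v'=v''=(1,1)$, no
coproduct is regular, even modulo $\hbar$.
\end{Thm}

\begin{proof}
Set $\hbar=0$ and absorb $\epsilon$ as before. In each tensor factor of $B$, the
elements $E_1,F_1,w_1-w_0$ span a Lie algebra $\fs\cong\mathfrak{sl}_2$ and
generate the ring of functions on its nilpotent cone $\mathcal N$. The factor is
the Poisson algebra $\BC[x^{\pm1},p]\otimes\BC[\mathcal N]$, where $x=u_0u_1$ and
$p=w_0$. Moreover $E_0=x^{-1}F_1$ and $F_0=xE_1$.

By~\eqref{E:drinfeld} and Proposition~\ref{P:order}(a), $\Delta_0(A)$ contains
$E'_i+E''_i$ and $F'_i+F''_i$. Taking brackets, we see that it contains the
elements
\begin{equation}\label{E:loop}
e'x'^{\,k}+e''x''^{\,k}\quad(e\in\fs,\ k\in\BZ),\qquad\text{as well as}\quad C+\Omega.
\end{equation}
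Give $x$ weight $0$, and give $p$ and $\fs$ weight $1$. By
Proposition~\ref{P:kron}, $\Omega$ has weight $2$, does not involve $p',p''$, and
does not lie in $B$. By Theorem~\ref{T:formal}, it suffices to show that no
$\psi=e^{\{\cdot,b\}}$, $b\in\widehat B_{<0}$, maps all the
elements~\eqref{E:loop} into $B$. Suppose that one does, and put
$R=\BC[x'^{\pm1},x''^{\pm1}]$.

The map $\psi$ preserves the closed Poisson ideals $(\fs')$ and $(\fs'')$. Modulo
the second, all $\psi(e')\psi(x')^k$, $k\in\BZ$, lie in the normal noetherian
domain $B/(\fs'')$. So $\psi(x')$ is a unit of this domain. Units are
homogeneous, so $\psi(x')\equiv x'$. Likewise $\psi(x'')\equiv x''$ modulo
$(\fs')$. It follows that $b\equiv b_0$ modulo $I=(\fs',\fs'')$, with
$b_0\in\widehat R_{<0}$.

Modulo $I$ we have $C=p'^2+p''^2$, and the coefficient of $p''$ in
$\psi(C+\Omega)$ is $2\{p'',b_0\}$. Hence $b_0\in R$. Composing $\psi$ with the
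automorphism $e^{-\{\cdot,b_0\}}$ of $B$, we may assume that $b\in I$. Let
$b_1\in\widehat R\otimes(\fs'\oplus\fs'')$ be the part of $b$ of weight $1$. The
other parts raise the weight, and the elements~\eqref{E:loop} are homogeneous.
So we may assume that $b=b_1$.

Now $\psi$ is $\widehat R$-linear and acts on $\widehat R\otimes\fs'$ and
$\widehat R\otimes\fs''$ by orthogonal matrices. Their entries lie in $R$, because
$\psi(e'+e'')\in B$. For $p=p'$ or $p''$ we have $\psi(p)=p+f$, with
$f\in\widehat R\otimes(\fs'\oplus\fs'')$. For $e\in\fs'\oplus\fs''$ we have
$\{f,\psi(e)\}=-\{p,\psi(e)\}\in B$. So $\ad f$ has entries in $R$, and $f\in B$.
Thus $\psi(B)=B$, and $C+\Omega\in B$, a contradiction.
\end{proof}

\section{Shifted Yangians and Toda}

\subsection{ADE quivers}
In the setting of Section~\ref{SS:quiver}, suppose that the quiver is of type
ADE. Let $\mathbf Y_\mu$ be the shifted Yangian over $\BC[\hbar,m_{i,k}]$, where
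$\langle\mu,\alpha_i\rangle$ is the degree of $H_i(z)$.
By~\cite[Theorems~B.15 and~B.18]{bfn2}, there is a homomorphism
$\Phi\colon\mathbf Y_\mu\to\CA$ sending the generating series to $E_i(z)$,
$F_i(z)$, $H_i(z)$. For $\mathsf W=0$ it is
surjective~\cite[Theorem~A(b)]{weekes}. Let $\Delta_{\mu',\mu''}$ be the
coproduct of~\cite[Theorem~4.12]{fkprw}.

\begin{Thm}\label{T:yangian}
We have $(\Phi'\otimes\Phi'')\circ\Delta_{\mu',\mu''}=\epsilon\circ\Delta_\gamma\circ\Phi$.
\end{Thm}

\begin{proof}
Denote the left side by $\phi$. By~\cite[Lemma~2.5]{hz}, the differences
$$\phi(H_i^{(k)})-\Phi(H_i^{(k)}),\qquad\phi(E_i^{(k)})-\Phi'(E_i^{(k)}),\qquad
\phi(F_i^{(k)})-\Phi''(F_i^{(k)})$$
have degrees less than $0$, $0$ and $1$ respectively.

Define $E_j[g]\in\mathbf Y_\mu$, for polynomials $g(x)$, by linearity and
$E_j[x^k]=E_j^{(k+1)}$. Take logarithms in the relation between the $H$'s and
the $E$'s, and invert the Cartan matrix. This gives elements $P_{i,k}$ of the
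Cartan subalgebra of $\mathbf Y_\mu$ such that
\begin{equation}\label{E:power}
\Phi(P_{i,k})=\sum_rw_{i,r}^k,\qquad
[P_{i,k},E_j[g]]=\delta_{ij}E_j[(x^k-(x-\hbar)^k)g].
\end{equation}
Let $\tilde C=\frac12\sum P_{i,2}+\frac12\sum m_{i,k}^2$. The formula
of~\cite[Section~4.6]{fkprw} for the second Cartan generators holds for all
$\mu',\mu''$, by compatibility with the shift maps. It gives
$$\phi(\tilde C)=C+\Omega^Y,\qquad
\Omega^Y=\sum_{\beta>0}k_\beta\,\Phi'(F_\beta^{(1)})\Phi''(E_\beta^{(1)}),$$
where the constants $k_\beta$ depend only on the quiver. Clearly
$\partial\Omega^Y=0$.

Solve $CJ_Y=J_Y(C+\Omega^Y)$ in $1+\hD_{<0}$, and put $\phi'=J_Y\phi J_Y^{-1}$.
We claim that $\phi'=\epsilon\theta\Phi$. On the Cartan subalgebra this follows
as in Lemma~\ref{L:recog}. Suppose that $g\mapsto\phi'(E_j[g])_\nu$ is nonzero.
By~\eqref{E:power} with $k=2$, it is proportional to evaluation at some
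$x_0\in\BC(\ft,\hbar)$. Then~\eqref{E:power} gives
$$\sum_r\big(w_{i,r}^k-(w_{i,r}+\hbar\nu_{i,r})^k\big)
=\delta_{ij}\big(x_0^k-(x_0-\hbar)^k\big)\qquad\text{for all }i,k.$$
As the $m_{i,k}$ are central in $\mathbf Y_\mu$, this forces
$u^\nu=u_{j,r}^{-1}$ and $x_0=w_{j,r}$ for some $r$. The same argument applies to
the $F$'s. So $\phi'$ sends the generating series to expressions of the same
shape as $E_j(z)$ and $F_j(z)$, with some
$\tilde E_{j,r}\in\BC(\ft,\hbar)u_{j,r}^{-1}$ and
$\tilde F_{j,r}\in\BC(\ft,\hbar)u_{j,r}$.

The top components show that $\tilde E_{j,r}$ for primed $r$, and
$\tilde F_{j,r}$ for double primed $r$, are as in~\eqref{E:drinfeld}. The
coefficients of $u^0$ in the relations $[E_j^{(k)},F_j^{(1)}]=\hbar H_j^{(k)}$
determine all products $\tilde E_{j,r}\tilde F_{j,r}$, by a Vandermonde
determinant. So they determine the remaining elements. Since $\epsilon\theta\Phi$
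satisfies the same relations, the claim follows.

It remains to see that $\Omega^Y=\epsilon(\Omega)$. If $\mathsf W=0$, the claim
and the surjectivity of $\Phi$ show that $\epsilon\phi$ descends to a normalized
coproduct, so Theorem~\ref{T:formal} applies. In general, the twist by
$\operatorname{Hom}(\mathsf W'',V'')$ takes $\Omega$ to its unframed version, by
Lemma~\ref{L:change}(a,b). It does the same to $\Omega^Y$, since it removes the
factor $Z''_i$ from $E''_{i,r}$ and fixes $F'_{i,r}$.
\end{proof}

\subsection{The Toda lattice}
Now let $G$ be arbitrary and $N=0$. Bezrukavnikov and
Finkelberg~\cite[Theorem~3]{bf} identify $\CA$ with the quantum Toda algebra
$\CT_\hbar(G^\vee)$. The subalgebra $\BC[\ft,\hbar]^W$ goes to the center of
$U_\hbar(\mathfrak g^\vee)$ by the Harish-Chandra isomorphism. The class
$[\overline{\Gr}{}^\lambda_G]$ goes to the matrix coefficient
$\langle gv_{w_0\lambda},v^*_{-\lambda}\rangle$~\cite[Lemma~2.6]{fkprw}. So the
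Levi restriction of~\cite[Section~2.2]{fkprw} is a homomorphism
$\tau\colon\CA\to\CB$.

\begin{Thm}\label{T:toda}
We have $\tau=\kappa\circ\Delta_\gamma$, where $\kappa$ is an automorphism of
$\CB$ of the form $f(w)u^\mu\mapsto\varepsilon(\mu)f(w+\hbar\nu)u^\mu$, for a
character $\varepsilon$ of $\Lambda$ and a vector $\nu\in\ft^{W_L}$.
\end{Thm}

\begin{proof}
Let $U^\vee_\pm$ be the unipotent radicals of the two standard opposite parabolic
subgroups with Levi $L^\vee$, and let $\dot w=\dot w_0^L\dot w_0^{-1}$. To
compute $\tau$, one acts on functions which transform by the Whittaker character
$\psi$ under $U^\vee_-$ on the left and under $\dot w^{-1}U^\vee_+\dot w$ on the
right, and restricts to $L^\vee\dot w$.

Write a central element as a sum of PBW monomials $\mathbf e\,\mathbf l\,\mathbf f$
for $\fu^\vee_+\oplus\mathfrak l^\vee\oplus\fu^\vee_-$. Up to sign, such a monomial
acts at $\ell\dot w$ by
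$\psi(\mathbf f)\,\psi(\Ad_{\ell\dot w}^{-1}\mathbf e)\,\mathbf l$. The terms with
$\mathbf e=\mathbf f=1$ give the Harish-Chandra projection
$f(w)\mapsto f(w+\hbar\nu)$. The others have negative degree. For $C$ the others
have $\mathbf l=1$, so they are functions on $L^\vee$ and commute with the
character $u^\gamma$.

Let $\phi$ be $\tau$ followed by the translation by $-\hbar\nu$. By
Lemma~\ref{L:recog}, $\phi$ is conjugate to a twist, with factors $c'_\mu$.
Restricting matrix coefficients shows that $\tau[\overline{\Gr}{}^\lambda_G]$ is a
nonzero multiple of $[\overline{\Gr}{}^\lambda_L]$. Comparing the coefficients of
$u^\lambda$, we see that $c'_\lambda/c_\lambda$ is constant for dominant
$\lambda$. So $c'/c$ is a character $\varepsilon$ of $\Lambda$.

The rescaling by $\varepsilon$ takes symbols to top components of elements of
$\phi(\CA)$. By Proposition~\ref{P:symbol}(b) it maps $\CB$ into itself, and
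bijectively, as it is diagonalizable. Thus $\varepsilon^{-1}\phi$ is a normalized
coproduct, and it equals $\Delta_\gamma$.
\end{proof}

For the quiver with one vertex, no arrows and no framing,
Theorems~\ref{T:yangian} and~\ref{T:toda} both apply. Together they recover the
compatibility of~\cite[Theorem~6.12]{fkprw}, where the shift and the signs are
made explicit.

\end{document}
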